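\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\inv}{|_{q\rightarrow q^{-1}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
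\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title{Reciprocity for zeta functions of groups and rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the generic local zeta functions counting sublattices that are closed under an arbitrary finite family of multilinear operations. We prove that inverting the prime turns such a function, up to an explicit factor, into the zeta function of the `interior' closed sublattices. This contains Voll's functional equations for subring zeta functions and for homogeneous nilpotent submodule zeta functions. We deduce Voll's conjecture on the degrees of submodule zeta functions, and a necessary and sufficient condition for the ideal zeta function of any ring to satisfy local functional equations. The condition is made structural in class~$3$ and in the graded case, and homogeneity turns out not to be necessary. We also obtain functional equations for the pro-isomorphic zeta functions of all naturally graded nilpotent groups, in particular of all those of class~$2$.
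\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a ring, that is, a finitely generated abelian group with a bi-additive product. Grunewald, Segal and Smith \cite{GSS} attached to $L$ Dirichlet series $\zeta^{\leq}_L(s)$, $\zeta^{\triangleleft}_L(s)$ and $\zeta^{\wedge}_L(s)$. They count, by index, the subrings, the ideals, and the subrings with the same profinite completion as~$L$. Each is an Euler product of rational functions in~$p^{-s}$. A finitely generated torsion-free nilpotent group (a \emph{$\T$-group}) has three analogous zeta functions. At almost all primes they agree with those of a nilpotent Lie ring \cite[Theorem~4.1]{GSS}.

The main theorem of Voll's paper \cite{V10} states that, if $L$ has rank $n$, then
\begin{equation}\label{voll}
\zeta^{\leq}_{L,p}(s)|_{p\rightarrow p^{-1}}=(-1)^np^{\binom n2-ns}\zeta^{\leq}_{L,p}(s)
\end{equation}
for almost all $p$. Here $p\rightarrow p^{-1}$ inverts $p$, $p^{-s}$ and the Frobenius eigenvalues which occur in a formula for the local factor.

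Ideals behave less regularly. A functional equation holds for nilpotent Lie rings of class~$2$ \cite[Theorem~C]{V10}, but it can fail in class~$3$ \cite{dSW}. The strongest positive result known to us is \cite[Theorem~1.2]{V19}, extended to quiver representations by Lee and Voll~\cite{LV}. It applies to lattices invariant under a nilpotent algebra of endomorphisms which satisfies a \emph{homogeneity condition}. The problem of finding the exact scope of the symmetry for ideals is posed in \cite[Section~1]{V10} and \cite[Problem~4.3]{V11}. The possibility that homogeneity is necessary is raised, with a caveat, in \cite[Section~1.1]{V19}.

In this paper we compute the left-hand side of such equations whether or not they hold. We obtain
\begin{itemize}
\item[(A)] a reciprocity law for lattices with arbitrary multilinear operations,
\item[(B)] the degree of every generic local submodule zeta function, and an exact criterion for it to satisfy a functional equation,
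\item[(C)] structural forms of this criterion, and
\item[(D)] functional equations for pro-isomorphic zeta functions.
\end{itemize}

\subsection{Statement of results}\label{sec results}
Let $k$ be a number field with ring of integers~$\mcO$. We say that a statement holds for \emph{almost all $\lri$} if there is a ring $R=\mcO[1/r]$, $r\in\N$, such that it holds for every compact discrete valuation ring $\lri$, of either characteristic, which is an $R$-algebra. We write $\pi$ for a uniformiser of $\lri$ and $\Fq$ for its residue field. The operation $q\rightarrow q^{-1}$ is recalled in Section~\ref{sec inversion}. A local zeta function $Z$ \emph{satisfies a functional equation} if $Z\inv=\gamma q^{-es}Z$ for some $\gamma\in\C$ and $e\in\Z$.

Let $L\neq0$ be a finitely generated torsion-free $\mcO$-module of rank~$n$. Fix a finite set $\mcC$ of endomorphisms of $L$, and a finite set $\mcM$ of multilinear maps $L\times\dots\times L\rightarrow L$, each with at least two arguments. Put $V=L\otimes k$. Let $A\subseteq\End_k(V)$ be the unital algebra generated by $\mcC$, and $J$ its Jacobson radical. For almost all $\lri$ the module $J_\lri=(J\cap\End(L))\otimes\lri$ acts on $L_\lri=L\otimes\lri$.

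A sublattice $\Lambda\leq L_\lri$ of finite index is \emph{closed} if it is closed under all operations in $\mcC$ and~$\mcM$. It is \emph{interior} if, in addition,
\[
\Lambda\subseteq\pi L_\lri,\qquad J_\lri\Lambda\subseteq\pi\Lambda,\qquad \mu(\Lambda,\dots,\Lambda)\subseteq\pi\Lambda\quad\text{for all }\mu\in\mcM.
\]
We set
\[
\zeta_{L}(s)=\sum_{\Lambda\text{ closed}}|L_\lri:\Lambda|^{-s},\qquad
\zeta^\circ_{L}(s)=\sum_{\Lambda\text{ interior}}|L_\lri:\Lambda|^{-s},
\]
suppressing $\lri$ from the notation. Let $\ell$ be the composition length of $L\otimes\Fq$ under~$\mcC$. Let $b=\sum_j\binom{m_j}2$, where the $m_j$ are the multiplicities of the distinct composition factors of $V\otimes\overline k$. If $\mcC$ generates a nilpotent algebra, then $\ell=n$ and $b=\binom n2$.

\begin{thmx}\label{thm A}
For all $(L,\mcC,\mcM)$ and almost all $\lri$,
\[
\zeta_L(s)\inv=(-1)^\ell q^{b}\,\zeta^\circ_L(s).
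\]
\end{thmx}

If $\mcC=\varnothing$ and $\mcM$ consists of the product of a ring, then $\Lambda$ is interior exactly when $\pi^{-1}\Lambda$ is closed. So $\zeta_L^\circ=q^{-ns}\zeta_L$, and we recover~\eqref{voll}.

Now let $\mcM=\varnothing$, so that $\zeta_L$ is a \emph{submodule zeta function}. The ideal zeta function of a ring arises by taking for $\mcC$ the left and right multiplications by additive generators. Define
\[
Z_i=\{x\in V\mid J^ix=0\},\qquad c=\min\{i\mid Z_i=V\},\qquad N=\sum_{i=0}^{c-1}\dim V/Z_i.
\]
For a nilpotent Lie ring, $(Z_i)$ is the upper central series and $c$ is the class. By the Wedderburn--Malcev theorem we may choose a semisimple subalgebra $S$ with $A=S\oplus J$. We also choose an $S$-stable \emph{splitting}
\[
V=V_1\oplus\dots\oplus V_c,\qquad Z_i=V_1\oplus\dots\oplus V_i.
\]
Each $C\in J_\lri$ is a sum $\sum_{e\geq1}C^{(e)}$, where $C^{(e)}$ \emph{has degree $e$}, meaning that it maps each $V_i$ to $V_{i-e}$. For $t\in\lri$ put
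\[
C_t=C^{(1)}+tC^{(2)}+t^2C^{(3)}+\cdots.
\]
Let $\mcX_t$ be the set of finite index sublattices of $L_\lri$ which are stable under $S_\lri=(S\cap\End(L))\otimes\lri$ and under all the $C_t$. Let $\zeta_L^{(t)}$ be its zeta function. Thus $\zeta^{(1)}_L=\zeta_L$, while $\zeta_L^{(0)}$ belongs to the associated graded module.

\begin{thmx}\label{thm B}
Let $\mcM=\varnothing$. For almost all $\lri$ the following hold.
\begin{enumerate}
\item[(a)] $\zeta_L(s)\inv=(-1)^\ell q^{b-Ns}\zeta^{(\pi)}_L(s)$.
\item[(b)] $\zeta_L$ satisfies a functional equation if and only if $\zeta_L=\zeta_L^{(\pi)}$. The symmetry factor is then $(-1)^\ell q^{b-Ns}$.
\item[(c)] $\zeta_L$ has degree $-N$ in $q^{-s}$, and $\lim_{s\rightarrow-\infty}q^{-Ns}\zeta_L(s)=(-1)^\ell q^{-b}$.
\end{enumerate}
If there is $W\in\Q(X,Y)$ with $\zeta_L(s)=W(q,q^{-s})$ for almost all $\lri$ of characteristic zero, then $\deg_XW=-b$.
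\end{thmx}

For nilpotent algebras of endomorphisms, part (c) and the last sentence are Voll's \cite[Conjecture~1.11]{V19}, which is proved there in the homogeneous case. The homogeneity condition says that, for some splitting, $J$ is generated by elements of degree~$1$. It makes $\mcX_t$ independent of~$t$. Hence (b) contains \cite[Theorem~C]{V10}, \cite[Theorem~1.2]{V19} and the univariate form of the main theorem of~\cite{LV}.

\begin{corollary}
Let $G$ be any $\T$-group, and let $N$ be the sum of the Hirsch lengths of the quotients $G/Z_i(G)$, $i\geq0$. For almost all $p$, the normal zeta function $\zeta^\triangleleft_{G,p}(s)$ has degree $-N$ in~$p^{-s}$.
\end{corollary}

In two situations we can remove all counting from the criterion in~(b). Call a lattice $M$ \emph{graded} if it is the direct sum of its intersections with the~$V_i$. For any lattice $\Lambda$, let $\gr\Lambda$ be the graded lattice whose $i$-th component is the projection of $\Lambda\cap Z_i$ to~$V_i$. Call $J$ \emph{graded} if it contains the components $C^{(e)}$ of its elements. Let $A_0$ be the $\lri$-algebra generated by $S_\lri$ and all $C^{(1)}$, $C\in J_\lri$.

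\begin{thmx}\label{thm C}
Let $\mcM=\varnothing$. For almost all $\lri$ the following hold.
\begin{enumerate}
\item[(a)] If $c\leq3$, then $\zeta_L$ satisfies a functional equation if and only if every graded lattice in $\mcX_0$ is of the form $\gr\Lambda$ with $\Lambda$ closed.
\item[(b)] If $J$ is graded, and $c$ is arbitrary, then $\zeta_L$ satisfies a functional equation if and only if $J_\lri x\subseteq A_0x$ for all $x\in L_\lri$.
\end{enumerate}
In both cases the condition is equivalent to $\zeta_L=\zeta_L^{(0)}$.
\end{thmx}

The condition in (b) amounts to integral dependence (Proposition~\ref{prop integral}), which is weaker than homogeneity.

\begin{corollary}\label{cor examples}
There are nilpotent Lie rings of class $3$ with the following properties.
\begin{enumerate}
\item[(a)] One, of rank $10$, violates the homogeneity condition for every splitting. Yet its ideal zeta function satisfies a functional equation at almost all primes.
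\item[(b)] One, of rank $9$, has an ideal zeta function which, for large $p$, satisfies a functional equation at $p$ if and only if $p\equiv3\pmod4$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm C}(a) does not extend to $c=4$ (Example~\ref{exa fil}). When $c\geq4$ and $J$ is not graded, we have only the numerical criterion of Theorem~\ref{thm B}(b). We do not know whether it is always equivalent to $\zeta_L=\zeta_L^{(0)}$. As in \cite{V10}, we have no control over the excluded primes.

Our last result concerns the pro-isomorphic zeta function $\zeta^\wedge$.

\begin{thmx}\label{thm D}
Let $L$ be a ring such that $L\otimes\Q$ has a grading $\bigoplus_{i\geq1}V^i$ and is generated by~$V^1$. Put $w=\sum_ii\dim V^i$. There is an integer $e$ such that, for almost all~$p$,
\[
\zeta^\wedge_{L,p}(s)|_{p\rightarrow p^{-1}}=(-1)^{\rho}p^{e-ws}\zeta^\wedge_{L,p}(s).
\]
Here $\rho$ is the split rank of the automorphism group of $L\otimes\mathbb F_p$.
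\end{thmx}

Every nilpotent Lie algebra of class $2$ has such a grading, so Theorem~\ref{thm D} applies to all $\T$-groups of class~$2$. Some hypothesis is needed, by an example of Berman and Klopsch~\cite{BK}. Earlier general results \cite{dSL,Be,dS} impose conditions on the automorphism group and its representation. The exponent $w$ is the one predicted by Berman, Klopsch and Onn; see \cite[Section~1.3]{BGS}.

\subsection{Methodology and related work}
Like Voll, we combine Denef's formula \cite{De}, Poincar\'e duality in the manner of Denef and Meuser \cite{DM}, and Stanley's reciprocity theorem for cones. The idea that inverting $p$ should exchange weak and strict inequalities, and that this should govern ideal zeta functions, goes back to a conjecture of du Sautoy and Woodward on cone integrals \cite[Chapter~4]{dSW}. A related duality for motivic zeta functions is due to Bittner~\cite{Bi}.

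The difference from \cite{V10,V19,LV} lies in the parametrisation of lattices. Those papers use elementary divisors and integrate over flag varieties. We integrate over the stabiliser of the single flag~$(Z_i)$. Right multiplication by a suitable cocharacter then scales every function defining closedness with a \emph{positive} weight. This makes all the cones in Denef's formula full-dimensional, so that Stanley's theorem applies to them directly. The weights need not be equal, which is why homogeneity plays no role.

Shifting lattices by a diagonal matrix adapted to $(Z_i)$, as in Section~\ref{sec B}, is an idea from \cite{V19}. The positivity arguments for Theorem~\ref{thm C} are modelled on Stanley's characterisation of Gorenstein domains by their Hilbert series~\cite{St}.

\subsection{Layout and notation}
Section~\ref{sec integrals} proves a reciprocity law for a class of $p$-adic integrals. Theorems~\ref{thm A} to~\ref{thm D} are derived from it in Section~\ref{sec applications}. We write $\N=\{1,2,\dots\}$, and $K$ for the fraction field of~$\lri$. Its valuation is $v$, and $|x|=q^{-v(x)}$. We put $Y=q^{-s}$. Objects over $k$ are evaluated on $\lri$, $K$ and $\Fq$ through fixed models over~$R$. We enlarge $R$ finitely many times, as needed.

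\section{Reciprocity for some $p$-adic integrals}\label{sec integrals}

\subsection{Inverting $q$}\label{sec inversion}
We follow \cite{DM}; compare \cite[Section~4]{Ro}. Call a function of $f\in\Z$ \emph{exponential} if it is a finite sum $\sum_\alpha\alpha^fP_\alpha(Y)$ with $\alpha\in\C^\times$ and $P_\alpha\in\C[Y^{\pm1}]$. By Vandermonde's determinant, it is determined by its values at $f\geq1$.

Fix $\lri$, and let $\lri_f$ be its unramified extension of degree~$f$. Suppose that $Z$ assigns to each $\lri_f$ a rational function in $Y$, where $Y$ now stands for~$q^{-fs}$. We call $Z$ \emph{admissible} if this function equals $P(f)/Q(f)$, where $P$ and $Q$ are exponential and, for every $f\neq0$, $Q(f)$ is a polynomial in $Y$ with non-zero constant term. Then $Z[f]:=P(f)/Q(f)$ is defined for all $f\neq0$ and does not depend on the choice of $P$ and~$Q$. We set
\[
Z\inv:=Z[-1](Y^{-1}).
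\]
This operation respects sums and products. If $E$ is smooth and projective of pure dimension $m$ over $\Fq$, the trace formula and Poincar\'e duality give
\begin{equation}\label{poincare}
|E(\Fq)|\,\big|_{q\rightarrow q^{-1}}=q^{-m}|E(\Fq)|.
\end{equation}
So the definition agrees with that of \cite{V10,V19}.

\subsection{A template theorem}
Let $X$ be a smooth, geometrically irreducible, quasi-projective $k$-variety of dimension $d-1$. Let $\omega$ be a nowhere vanishing top-degree form on~$X$. Let $g_0,g_1,\dots,g_r$, with $r\geq1$, be nowhere vanishing regular functions on~$X$. Given integers $a,w_0,\dots,w_r$, define $F_j(x,t)=g_j(x)t^{w_j}$ on $X\times\Gm$ and
\[
I(s)=\int_{|F_1|,\dots,|F_r|\leq1}|F_0|^s\,|t|^a\left|\omega\wedge\frac{dt}{t}\right|,
\]
an integral over a subset of $X(K)\times K^\times$. Define $I^\circ(s)$ in the same way, with the strict inequalities $|F_1|,\dots,|F_r|<1$.

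\begin{theorem}\label{thm template}
Suppose that $w_1,\dots,w_r>0$ and that, for almost all $\lri$, the integral $I(s)$ converges for all large real~$s$. Then, for almost all $\lri$, both $I$ and $I^\circ$ are admissible, and
\[
I(s)\inv=q^dI^\circ(s).
\]
\end{theorem}

\begin{proof}
By Hironaka's theorem, $X$ is open in a smooth projective variety $\overline X$ whose boundary is a strict normal crossings divisor $\bigcup_uE_u$. Write
\[
\operatorname{div}g_j=\sum_uN_{ju}E_u,\qquad\operatorname{div}\omega=\sum_u(\nu_u-1)E_u,
\]
with integers $N_{ju},\nu_u$ of any sign. We may assume that all this holds over~$R$. Then each $E_U=\bigcap_{u\in U}E_u$ is empty, or smooth and projective of relative dimension $d-1-|U|$. Below, $U$, $U'$ and $U''$ range over the index sets with non-empty intersection. Let $c_U$ be the number of points of $\overline X(\Fq)$ which lie on $E_u$ exactly for $u\in U$.

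\emph{Step 1: explicit formulae.} Take a point counted by~$c_U$. As in \cite[Theorem~3.1]{De}, the points of $\overline X(K)=\overline X(\lri)$ reducing to it are parametrised by $z\in(\pi\lri)^{d-1}$, in such a way that
\[
|g_j|=\prod_{u\in U}|z_u|^{N_{ju}},\qquad|\omega|=\prod_{u\in U}|z_u|^{\nu_u-1}|dz|.
\]
For $(m,\tau)\in\mathbb R^U\times\mathbb R$ put
\[
\alpha(m,\tau)=\sum_u\nu_um_u+a\tau,\qquad\lambda_j(m,\tau)=\sum_uN_{ju}m_u+w_j\tau.
\]
The set where $v(z_u)=m_u$ for all $u\in U$ and $v(t)=\tau$ has measure $q^{-d}(q-1)^{|U|+1}q^{-\alpha(m,\tau)}$. On it, $v(F_j)=\lambda_j(m,\tau)$. Hence
\begin{equation}\label{denef}
I=q^{-d}\sum_Uc_U(q-1)^{|U|+1}\Xi_U,\qquad I^\circ=q^{-d}\sum_Uc_U(q-1)^{|U|+1}\Xi^\circ_U.
\end{equation}
Here $\Xi_U$ is the sum of $q^{-\alpha}Y^{\lambda_0}$ over all $(m,\tau)\in\N^U\times\Z$ with $\lambda_1,\dots,\lambda_r\geq0$. The sum $\Xi_U^\circ$ is defined likewise, with $\lambda_1,\dots,\lambda_r>0$.

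\emph{Step 2: the cones.} Consider
\[
\mathscr C_U=\{(m,\tau)\in\mathbb R_{\geq0}^U\times\mathbb R\mid\lambda_1,\dots,\lambda_r\geq0\}.
\]
This cone is pointed because $w_1\neq0$. As $w_1,\dots,w_r>0$, its defining inequalities are all strict when every $m_u$ is positive and $\tau$ is large. So $\mathscr C_U$ has dimension $|U|+1$, and its interior is given by the strict inequalities. The sum of $q^{-\alpha}Y^{\lambda_0}$ over its lattice points is therefore $\sum_{U'\subseteq U}\Xi_{U'}$, and the sum over its interior lattice points is~$\Xi^\circ_U$.

There are rings $\lri$ of arbitrarily large residue characteristic with $c_U\neq0$. So our hypothesis shows that $\Xi_U$ converges for some $q$ and all large~$s$. The set of points summed in $\Xi_U$ is non-empty, and is stable under adding any lattice point $\xi$ of~$\mathscr C_U$. Thus, for $\xi\neq0$, either $\lambda_0(\xi)>0$, or $\lambda_0(\xi)=0$ and $\alpha(\xi)>0$. It follows that $\Xi_U$ and $\Xi_U^\circ$ are rational, with denominators which are products of factors $1-q^{-\alpha(\xi)}Y^{\lambda_0(\xi)}$ for such~$\xi$. These factors keep a non-zero constant term when $q$ is replaced by $q^f$, $f\neq0$. This proves admissibility.

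Stanley's reciprocity theorem \cite[Theorem~4.3]{BR} concerns the lattice point generating function of a pointed rational cone~$\mathscr C$. It says that inverting the variables gives $(-1)^{\dim\mathscr C}$ times the generating function of the interior. Hence
\[
\Big(\sum_{U'\subseteq U}\Xi_{U'}\Big)\Big|_{q\rightarrow q^{-1}}=(-1)^{|U|+1}\Xi^\circ_U,
\]
and M\"obius inversion yields
\begin{equation}\label{xi}
\Xi_U\inv=(-1)^{|U|+1}\sum_{U'\subseteq U}\Xi^\circ_{U'}.
\end{equation}

\emph{Step 3: the strata.} We have $|E_U(\Fq)|=\sum_{U''\supseteq U}c_{U''}$, and therefore $c_U=\sum_{U'\supseteq U}(-1)^{|U'\setminus U|}|E_{U'}(\Fq)|$. By \eqref{poincare},
\begin{equation}\label{strata}
\begin{split}
c_U\inv&=q^{|U|+1-d}\sum_{U\subseteq U'\subseteq U''}(-q)^{|U'\setminus U|}c_{U''}\\
&=q^{|U|+1-d}\sum_{U''\supseteq U}(1-q)^{|U''\setminus U|}c_{U''}.
\end{split}
\end{equation}
Substituting \eqref{xi} and \eqref{strata} in \eqref{denef} gives
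\[
I\inv=\sum_{U''}c_{U''}(q-1)^{|U''|+1}\sum_{U'\subseteq U\subseteq U''}(-1)^{|U''\setminus U|}\,\Xi^\circ_{U'}.
\]
For fixed $U'$ and $U''$, the sum over $U$ vanishes unless $U'=U''$. So the right-hand side equals $q^dI^\circ$.
\end{proof}

\subsection{A first application: Integrals over algebraic groups}
Let $H$ be a connected linear algebraic $k$-group, $\chi$ a character of $H$, and $\delta:\Gm\rightarrow H$ a cocharacter. Let $F_1,\dots,F_r$, with $r\geq1$, be non-zero regular functions on $H$ such that
\begin{equation}\label{weights}
F_j(h\delta(t))=t^{w_j}F_j(h),\qquad w_j>0.
\end{equation}
With $dh$ the left Haar measure on $H(K)$ giving $H(\lri)$ mass $1$, set
\[
Z(s)=\int_{|F_1|,\dots,|F_r|\leq1}|\chi(h)|^s\,dh,\qquad Z^\circ(s)=\int_{|F_1|,\dots,|F_r|<1}|\chi(h)|^s\,dh.
\]
Let $b(H)$ be the dimension of the unipotent radical of a Borel subgroup of~$H_{\overline k}$. For almost all $\lri$ it is the same for the reduction~$H_{\Fq}$. Let $\rho$ be the split rank of~$H_{\Fq}$.

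\begin{corollary}\label{cor groups}
Suppose that, for almost all $\lri$, $Z(s)$ converges for all large real~$s$. Then, for almost all $\lri$, both $Z$ and $Z^\circ$ are admissible, and
\[
Z(s)\inv=(-1)^\rho q^{b(H)}Z^\circ(s).
\]
As a function of $f$, the sign $(-1)^\rho$ for $\lri_f$ is the restriction of an even exponential function.
\end{corollary}

\begin{proof}
By \eqref{weights}, $\delta$ is non-trivial. After dividing $\delta$ and the $w_j$ by the order of $\ker\delta$, we may assume that $\delta$ is injective. The $\Gm$-torsor $H\rightarrow H/\delta(\Gm)$ has a section $\sigma$ over a dense affine open subset~$X$. Shrinking $X$, we may assume that no $g_j=F_j\circ\sigma$ has a zero. Put $g_0=\chi\circ\sigma$.

The map $(x,t)\mapsto\sigma(x)\delta(t)$ identifies $X\times\Gm$ with a dense open subset of~$H$. For almost all $\lri$, its complement in $H(K)$ has measure zero. Let $d=\dim H$, and let $\Omega$ be a generator of the left-invariant $d$-forms on the model of~$H$. Right translation by $\delta(t)$ multiplies $\Omega$ by $t^a$ for some $a\in\Z$. So $\Omega$ pulls back to a form $t^a\omega\wedge dt/t$. The measure $|\Omega|$ gives $H(\lri)$ mass $q^{-d}|H(\Fq)|$. Therefore
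\begin{equation}\label{Z and I}
Z=\frac{q^d}{|H(\Fq)|}I,\qquad Z^\circ=\frac{q^d}{|H(\Fq)|}I^\circ,
\end{equation}
with $I$ and $I^\circ$ as in Theorem~\ref{thm template}.

By Lang's theorem, $H_{\Fq}$ has a Borel subgroup $B$ and a maximal torus $T\subseteq B$, both defined over $\Fq$, and
\[
|H(\mathbb F_{q^f})|=q^{fb(H)}\det(q^f-\Phi^f)\,|(H/B)(\mathbb F_{q^f})|.
\]
Here $\Phi$ is the automorphism of finite order which Frobenius induces on the character lattice of~$T$. Its eigenvalue $1$ has multiplicity $\rho$, so $\det(-\Phi)=(-1)^\rho$. The sign for $\lri_f$ is thus $\det(-\Phi^f)$, which is exponential and even in~$f$.

The variety $H/B$ is smooth and projective of dimension $d-b(H)-\dim T$. Inversion therefore multiplies the three factors above, for $f=1$, by $q^{-2b(H)}$, by $(-1)^\rho q^{-\dim T}$, and by $q^{b(H)+\dim T-d}$. Hence
\[
|H(\Fq)|\,\big|_{q\rightarrow q^{-1}}=(-1)^\rho q^{-b(H)-d}|H(\Fq)|.
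\]
Applied to each $\lri_f$, this also shows that the exponential function $f\mapsto|H(\mathbb F_{q^f})|$ has no zero at negative~$f$. The claim now follows from \eqref{Z and I} and Theorem~\ref{thm template}.
\end{proof}

\section{Applications to zeta functions of groups and rings}\label{sec applications}

\subsection{Lattices with multilinear operations}\label{sec A}
We prove Theorem~\ref{thm A}. Choose $S$ and a splitting as in Section~\ref{sec results}; they depend only on~$\mcC$. For suitable $R$ we have the following.
\begin{enumerate}
\item[(i)] $L_R=L_1\oplus\dots\oplus L_c$, where the $L_i=L_R\cap V_i$ are free.
\item[(ii)] The unital $R$-algebra generated by $\mcC$ is $S_R\oplus J_R$, and $S_R$ is separable over~$R$.
\item[(iii)] For each $i<c$ there are $C_1,\dots,C_m\in J_R^i$ such that the map $x\mapsto(C_1x,\dots,C_mx)$ is a split injection $L_{i+1}\oplus\dots\oplus L_c\rightarrow L_R^m$. (For $i=0$ we take the identity.)
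\end{enumerate}
We keep the symbols $V_i$, $Z_i$ after base change to $K$, and $L_i$ after base change to~$\lri$.

Let $H$ be the group of $S$-linear automorphisms of $V$ which preserve every~$Z_i$. It is the unit group of a $k$-algebra, so it is connected. For almost all $\lri$, the group $H(K)$ has the same description over $K$, and $H(\lri)$ is the stabiliser of $L_\lri$ in it.

\begin{lemma}\label{lem transitive}
The $S_\lri$-stable full lattices in $L\otimes K$ are the lattices $hL_\lri$ with $h\in H(K)$.
\end{lemma}

\begin{proof}
The ring $\lri$ is complete with finite residue field. So the separable algebra $S_\lri$ is a product of matrix algebras over unramified extensions of~$\lri$. Hence every $S_\lri$-lattice is projective, and is determined up to isomorphism by its $K$-span.

If $\Lambda$ is $S_\lri$-stable, then $(\Lambda\cap Z_i)/(\Lambda\cap Z_{i-1})$ is therefore isomorphic to $L_i$, and the filtration $(\Lambda\cap Z_i)_i$ splits. This gives an $S_\lri$-linear filtered isomorphism $h:L_\lri\rightarrow\Lambda$. The converse is clear.
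\end{proof}

Let $\delta(t)\in H$ act on $V_i$ as $t^{c+i}$. Choose a basis of $L_R$ adapted to~(i). Let $F_1,\dots,F_r$ be the non-zero functions of $h\in H$ in the following list.
\begin{enumerate}
\item[(1)] The matrix entries of $h$. Those in a column belonging to $V_j$ have weight $c+j$ in the sense of~\eqref{weights}.
\item[(2)] The matrix entries of $h^{-1}Ch$, for $C$ in a finite set spanning~$J_R$. An entry from $V_j$ to $V_i$ has weight $j-i$. It vanishes on $H$ unless $i<j$, because $JZ_j\subseteq Z_{j-1}$.
\item[(3)] The structure constants of $h^{-1}\mu(h\,\cdot\,,\dots,h\,\cdot\,)$, for $\mu\in\mcM$. Their weights are at least $2(c+1)-2c=2$.
\end{enumerate}
All these weights are positive.

The lattice $hL_\lri$ is a closed sublattice of $L_\lri$ if and only if all $|F_j(h)|\leq1$. It is interior if and only if all $|F_j(h)|<1$. Its index is $|\det h|^{-1}$. By Lemma~\ref{lem transitive}, and since each coset $hH(\lri)$ has mass~$1$, we get $\zeta_L=Z$ and $\zeta_L^\circ=Z^\circ$ for $\chi=\det$. These series converge for $s>n$, by comparison with the sum over all sublattices.

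Over $\overline k$, the group $H$ is a parabolic subgroup of $\prod_j\GL_{m_j}$, so $b(H)=b$. Over $\Fq$, it is a parabolic subgroup of a product of Weil restrictions of groups $\GL_{m}$. There is one factor for each simple $S_\lri$-module occurring in $L\otimes\Fq$, and $m$ is its multiplicity. So $\rho=\ell$. Theorem~\ref{thm A} now follows from Corollary~\ref{cor groups}.\qed

\subsection{Submodule zeta functions}\label{sec B}
We prove Theorem~\ref{thm B}. Let $\Delta$ act on $V_i$ as~$\pi^i$. It commutes with $S_\lri$, and $|L_\lri:\Delta L_\lri|=q^{\sum_ii\dim V_i}=q^N$.

\begin{lemma}\label{lem interior}
The interior lattices are the lattices $\Delta\Lambda$ with $\Lambda\in\mcX_\pi$. In particular $\zeta_L^\circ=Y^N\zeta_L^{(\pi)}$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be interior and $x\in\Lambda'$. For each $i\geq0$ we have $J_\lri^ix\subseteq\pi^i\Lambda'\subseteq\pi^{i+1}L_\lri$. By (iii), the component of $x$ in $L_{i+1}$ is divisible by~$\pi^{i+1}$. Hence $\Lambda'=\Delta\Lambda$ for some $\Lambda\subseteq L_\lri$.

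Conversely, $\Delta\Lambda\subseteq\pi L_\lri$ for every $\Lambda\subseteq L_\lri$. Finally, $\pi^{-1}\Delta^{-1}C\Delta=C_\pi$ for $C\in J_\lri$. So $J_\lri\Delta\Lambda\subseteq\pi\Delta\Lambda$ if and only if $\Lambda$ is stable under all~$C_\pi$.
\end{proof}

Part (a) follows from this lemma and Theorem~\ref{thm A}. Both $\zeta_L$ and $\zeta_L^{(\pi)}$ are power series in $Y$ with constant term~$1$. Comparing lowest terms in a putative functional equation gives~(b).

For (c), apply (a) to each $\lri_f$. We obtain
\[
\zeta_L[-f](Y^{-1})=\varepsilon(f)\,q^{fb}\,Y^N\zeta_L^{(\pi)}[f](Y)\qquad(f\geq1),
\]
where $\varepsilon$ is an even exponential function with $\varepsilon(1)=(-1)^\ell$. After clearing denominators this is an identity of exponential functions. It therefore holds for $f=-1$ as well:
\begin{equation}\label{reverse}
\zeta_L[1](Y^{-1})=(-1)^\ell q^{-b}\,Y^N\zeta_L^{(\pi)}[-1](Y).
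\end{equation}
Write $\zeta_L^{(\pi)}[f]=P(f)/Q(f)$ as in Section~\ref{sec inversion}. For $f\geq1$, the difference $P(f)-Q(f)$ involves only positive powers of~$Y$. So the same is true for $f=-1$. As $Q(-1)$ has non-zero constant term, $\zeta_L^{(\pi)}[-1]=1+O(Y)$. Now \eqref{reverse} gives~(c).

Finally, suppose that $\zeta_L=W(q,Y)$ for almost all $\lri$ of characteristic zero. Then $\zeta_L\inv=W(q^{-1},Y^{-1})$ for large~$q$. By (a), for a suitable sign the function
\[
W'(X,Y)=\pm X^{-b}Y^{-N}W(X^{-1},Y^{-1})
\]
satisfies $W'(q,Y)=\zeta_L^{(\pi)}$ for infinitely many~$q$. Expand $W'$ in powers of~$Y$. Its coefficients are rational functions of $X$ which take integer values at infinitely many integers, so they are polynomials. Thus $W'\in1+Y\Q[X][[Y]]$.

Write $W'=X^eP_1/P_2$, with $P_1,P_2\in\Q[X,Y]$ not divisible by~$X$. Clearing denominators and setting $X=0$ excludes both $e>0$ and $e<0$. So $e=0$, which means that $\deg_XW=-b$.\qed

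\subsection{Class $3$ and the graded case}\label{sec C}
We prove Theorem~\ref{thm C}. By Theorem~\ref{thm B}(b), we must decide when $\zeta_L^{(1)}=\zeta_L^{(\pi)}$.

\begin{proof}[Proof of Theorem~\ref{thm C}\textup{(a)}]
Put $V_i=0$ for $i>c$. If $\Lambda\in\mcX_t$, then $\gr\Lambda$ lies in $\mcX_0$ and has the same index as~$\Lambda$. Fix a graded lattice $M=M_1\oplus M_2\oplus M_3\in\mcX_0$. Let $n_M(t)$ be the number of $\Lambda\in\mcX_t$ with $\gr\Lambda=M$. Note that $n_M(0)\geq1$.

Let $\mcU$ be the $\lri$-lattice of $S_\lri$-linear maps $u=u^{(1)}+u^{(2)}$, with $u^{(e)}$ of degree $e$, such that $uM\subseteq L_\lri$. As $M$ is projective, the $S_\lri$-stable lattices $\Lambda\subseteq L_\lri$ with $\gr\Lambda=M$ are the $(1+u)M$ with $u\in\mcU$. The elements of $\mcU$ which give the same lattice as $u$ form the set $u+(1+u)\mcU_M$, where $\mcU_M=\{u'\in\mcU\mid u'M\subseteq M\}$. Multiplication by $1+u$ is unipotent, so the additive Haar measure of this set does not depend on~$u$.

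Maps of degree $3$ or more vanish, so
\[
(1+u)^{-1}C_t(1+u)=C^{(1)}+tC^{(2)}+[C^{(1)},u^{(1)}].
\]
Thus $(1+u)M\in\mcX_t$ if and only if
\begin{equation}\label{linear}
\big(tC^{(2)}+[C^{(1)},u^{(1)}]\big)M_3\subseteq M_1\qquad\text{for all }C\in J_\lri.
\end{equation}
This condition is $\lri$-linear in $(t,u)$. Hence the $t\in\lri$ for which it has a solution $u\in\mcU$ form an ideal~$\mathfrak a_M$. For $t\in\mathfrak a_M$, the solutions form a coset of the group of solutions for $t=0$, so $n_M(t)=n_M(0)$. For other $t$ we have $n_M(t)=0$. Therefore
\[
\zeta_L^{(t)}(s)=\sum_{M:\ t\in\mathfrak a_M}n_M(0)\,|L_\lri:M|^{-s}.
\]

All coefficients here are positive. So $\zeta_L^{(1)}=\zeta_L^{(\pi)}$ if and only if no $\mathfrak a_M$ equals~$\pi\lri$. Likewise, $\zeta_L^{(1)}=\zeta_L^{(0)}$ if and only if every $\mathfrak a_M$ equals~$\lri$, and this is the lifting condition of the theorem. It remains to show that, if some $\mathfrak a_M$ is proper, then some $\mathfrak a_{M'}$ equals~$\pi\lri$.

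Put $M(j)=M_1\oplus M_2\oplus\pi^jM_3\in\mcX_0$. If $(t,u)$ solves \eqref{linear} for $M(j+1)$, then $(\pi t,\pi u)$ solves it for~$M(j)$. Hence $\pi\mathfrak a_{M(j+1)}\subseteq\mathfrak a_{M(j)}$. For large $j$ the pair $(1,0)$ is a solution, so $\mathfrak a_{M(j)}=\lri$. For the largest $j$ with $\mathfrak a_{M(j)}\neq\lri$ we conclude that $\mathfrak a_{M(j)}=\pi\lri$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm C}\textup{(b)}]
As $J$ is graded, $\mcX_t$ consists of the lattices in $\mcX_0$ which are stable under $t^{e-1}C$ for all $C\in J_\lri$ of degree $e\geq2$. So $\mcX_1\subseteq\mcX_\pi\subseteq\mcX_0$. Two of these sets have the same zeta function only if they are equal.

We claim that $\mcX_1=\mcX_\pi$ implies $\mcX_1=\mcX_0$. Let $\Lambda\in\mcX_0\setminus\mcX_1$, and put $\Lambda_j=\Lambda+\pi^jL_\lri\in\mcX_0$. Then $\Lambda_0\in\mcX_1$, while $\Lambda_j=\Lambda$ for large~$j$. Choose $j$ with $\Lambda_j\in\mcX_1$ and $\Lambda_{j+1}\notin\mcX_1$. Then
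\[
\pi J_\lri\Lambda_{j+1}\subseteq\pi\Lambda_j\subseteq\Lambda_{j+1},
\]
so $\Lambda_{j+1}\in\mcX_\pi\setminus\mcX_1$. This proves the claim.

If $J_\lri x\subseteq A_0x$ for all $x$, then clearly $\mcX_1=\mcX_0$. Conversely, if $\mcX_1=\mcX_0$, then $J_\lri x\subseteq A_0x+\pi^jL_\lri$ for all $j$, and so $J_\lri x\subseteq A_0x$.
\end{proof}

\begin{proposition}\label{prop integral}
Let $J$ be graded, and let $A'$ be the $k$-algebra generated by $S$ and the elements of $J$ of degree~$1$. Let $\mathcal I\subseteq k[V\times V^*]$ be the ideal generated by the bilinear forms $y(C'x)$, $C'\in A'$. Then $\zeta_L$ satisfies a functional equation for almost all $\lri$ if and only if the form $y(Cx)$ is integral over $\mathcal I$ for every $C\in J$.
\end{proposition}

\begin{proof}
By the elementary divisor theorem, $Cx\in A_0x$ if and only if
\[
v(y(Cx))\geq\min_{C'\in A_0}v(y(C'x))\qquad\text{for all }y\in L_\lri^*.
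\]
An equation of integral dependence gives this inequality for almost all~$\lri$.

Suppose instead that $y(Cx)$ is not integral over~$\mathcal I$. By the valuative criterion for integral dependence, the inequality fails at some point $(x,y)$ over $k'[[z]]$, for a finite extension $k'$ of~$k$. After truncating, we may take its coordinates to be polynomials in~$z$. Setting $z=\pi$ shows that the inequality fails over almost all completions of~$k'$. Now apply Theorem~\ref{thm C}(b).
\end{proof}

\subsection{Examples}
The first two examples prove Corollary~\ref{cor examples}. Throughout, $k=\Q$ and $\zeta_L$ is the ideal zeta function.

\begin{example}
Let $W=(x,y)/(x^3,y^3,x^2y^2)$, a quotient of ideals of $\Z[x,y]$. Its homogeneous components are
\[
W_1=\langle x,y\rangle,\qquad W_2=\langle x^2,xy,y^2\rangle,\qquad W_3=\langle x^2y,xy^2\rangle.
\]
Let $\xi$ and $\eta$ be multiplication by $x$ and~$y$. Let $\varphi$ send $x$ to $x^2y$ and kill the other six basis elements. These three operators commute. Form the Lie ring
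\[
L=\langle\xi,\eta,\varphi\rangle\ltimes W,
\]
in which both factors are abelian. It has rank $10$ and class~$3$. Its upper central series is split by
\begin{equation}\label{layers}
L_1=W_3,\qquad L_2=W_2\oplus\Z\varphi,\qquad L_3=W_1\oplus\Z\xi\oplus\Z\eta.
\end{equation}
The maps in $\ad L_3$ have degree $1$, and those in $\ad L_2$ have degree~$2$. So $J$ is graded. As $W_2=[L_3,L_3]$, we have $\ad W_2\subseteq A_0$. By Theorem~\ref{thm C}(b), there is a functional equation if and only if $[\varphi,l]\in A_0l$ for all $l\in L_\lri$.

Let $w=\alpha x+\beta y$ be the $W_1$-component of~$l$. Then $[\varphi,l]=\varphi w=\alpha x^2y$, and $A_0l$ contains
\[
\xi^2w=\beta x^2y,\qquad\eta^2w=\alpha xy^2,\qquad\xi\eta w=\alpha x^2y+\beta xy^2.
\]
We may assume $w\neq0$. If $v(\beta)\leq v(\alpha)$, then $\varphi w=(\alpha/\beta)\xi^2w$. Otherwise $\varphi w=\xi\eta w-(\beta/\alpha)\eta^2w$. So the criterion is met. Here $N=22$, and for almost all $p$
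\[
\zeta^\triangleleft_{L,p}(s)|_{p\rightarrow p^{-1}}=p^{45-22s}\zeta^\triangleleft_{L,p}(s).
\]

Suppose that $J$ were generated by elements of degree $1$ for some splitting. Then every element of $J$ which kills $Z_2$ and has image in $Z_1$ would lie in~$J^2$. The map $\ad\varphi$ is such an element. But on $W_1$ the elements of $J^2$ act as linear combinations of $\xi^2$, $\xi\eta$ and $\eta^2$. The formulae above show that $\varphi$ is not such a combination. So the homogeneity condition fails.
\end{example}

\begin{example}
Repeat the construction with $W_1=W_2=W_3=\Z[i]$. Let $\xi$ be the shift $W_1\rightarrow W_2\rightarrow W_3\rightarrow0$, let $\eta=i\xi$, and let $\varphi:W_1\rightarrow W_3$ be complex conjugation, extended by zero. The resulting Lie ring has rank $9$, and \eqref{layers} again splits its upper central series.

For $w\in W_1\otimes\Z_p$, the intersection of $A_0w$ with $W_3\otimes\Z_p$ is $(\Z[i]\otimes\Z_p)w$. The criterion therefore asks that $\overline w\in(\Z[i]\otimes\Z_p)w$ for all~$w$. If $p\equiv3\pmod4$ this holds, as $\Z[i]\otimes\Z_p$ is a discrete valuation ring. If $p\equiv1\pmod4$ it fails for $w=(1,0)\in\Z_p\times\Z_p$.
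\end{example}

\begin{example}\label{exa fil}
The Lie ring $\Fil_4$ has basis $z,x_1,\dots,x_4$. Its non-zero brackets are $[z,x_j]=x_{j+1}$ for $j\leq3$, and $[x_1,x_2]=x_4$. Its ideal zeta function is known not to satisfy functional equations \cite[Chapter~2]{dSW}.

Take $L_4=\langle z,x_1\rangle$, $L_3=\langle x_2\rangle$, $L_2=\langle x_3\rangle$ and $L_1=\langle x_4\rangle$. A graded lattice $M\in\mcX_0$ has $M_j=\pi^{a_j}L_j$ for $j\leq3$, with $a_1\leq a_2\leq a_3$, and $M_4\subseteq\pi^{a_3}L_4$. It is therefore itself an ideal. So the lifting condition of Theorem~\ref{thm C}(a) is not sufficient for $c=4$.
\end{example}

\subsection{Pro-isomorphic zeta functions}
We prove Theorem~\ref{thm D}. Here $\zeta^\wedge_L$ counts the $\lri$-subalgebras of $L_\lri$ which are isomorphic to~$L_\lri$. Let $G$ be the automorphism group scheme of $L_R$, and $H$ its identity component. We may assume that $G$ is smooth and that $G/H$ is finite \'etale. We may also assume that $L_R$ is the direct sum of the $L^i=L_R\cap V^i$, and is generated by~$L^1$.

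We have $(G/H)(K)=(G/H)(\lri)$, and $G(\lri)$ maps onto this group by Lang's theorem and Hensel's lemma. Hence $G(K)=H(K)G(\lri)$; compare~\cite{dSL}. It follows, as in \cite[Proposition~3.4]{GSS}, that
\[
\zeta_L^\wedge(s)=\int_D|\det h|^s\,dh,\qquad D=\{h\in H(K)\mid hL_\lri\subseteq L_\lri\}.
\]

Let $\delta(t)\in H$ act on $V^i$ as~$t^i$. In a homogeneous basis, the non-zero matrix entries of $h$ satisfy~\eqref{weights}. By Corollary~\ref{cor groups},
\[
\zeta_L^\wedge(s)\inv=(-1)^\rho q^{b(H)}\int_{D^\circ}|\det h|^s\,dh,\qquad D^\circ=\{h\in H(K)\mid hL_\lri\subseteq\pi L_\lri\}.
\]
Both $h$ and $h\delta(\pi)^{-1}$ are algebra automorphisms, and $L^1$ generates~$L_\lri$. So
\[
h\in D^\circ\iff hL^1\subseteq\pi L_\lri\iff h\delta(\pi)^{-1}L^1\subseteq L_\lri\iff h\delta(\pi)^{-1}\in D.
\]
Thus $D^\circ=D\delta(\pi)$. Right translation by $\delta(\pi)$ multiplies $|\det h|^s$ by~$q^{-ws}$. It multiplies the measure by $q^{-a}$, where the integer $a$ is defined by $\delta$ and the invariant form $\Omega$, and so is independent of~$\lri$. Theorem~\ref{thm D} follows with $e=b(H)-a$.\qed

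\end{document}
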